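# White noise for cubic NLS and Brownian motion for Schrödinger maps on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence, uniqueness and invariance of the law for the Schrödinger map equation on ℝ with Brownian initial data in the sphere or the hyperbolic plane. For the sphere, this flow is the equilibrium continuum limit of the classical Heisenberg spin chain. We deduce that white noise on ℝ is invariant for the focusing and the defocusing cubic NLS, modulo a spatially constant phase. The resulting flow is a limit of true NLS solutions, is continuous in almost critical weighted modulation spaces, and is mixing.

## 1. Introduction

We study, for $x\in\mathbb R$ and $\sigma=\pm1$,
$$iu_t+u_{xx}+\tfrac\sigma2|u|^2u=0, \tag{NLS}$$
$$X_t=X\times X_{xx}=\partial_x(X\times X_x). \tag{SM}$$
Here $X$ takes values in the sphere if $\sigma=1$ and in the hyperbolic plane if $\sigma=-1$. Formally, (NLS) preserves white noise and (SM) preserves Brownian motion.

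Angelopoulos, Killip and Vişan [1] record the invariance of white noise for (NLS), and of the Gibbs measure for the spherical (SM), as two well-known open problems. They also ask whether (SM) is the correct continuum limit of the Heisenberg chain in thermal equilibrium.

### Previous results

- The paper [1] solves integrable lattice analogues of the two problems.
- Deya [6] recently constructed the white noise flow for the *defocusing* Wick-ordered NLS on the *circle*, as a limit of Galerkin approximations, without a uniqueness statement. Earlier, Oh, Quastel and Valkó [16] showed that periodic white noise is a weak limit of invariant measures.
- On the line, (NLS) is globally well-posed in $H^s$ for $s>-\frac12$ [10] and in the modulation spaces $M_{2,q}$ for $q<\infty$ [17]. Global results without decay [13, 14] concern bounded continuous data. None of these classes contains white noise.
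- Statistically stationary solutions of (SM), smoother than Brownian motion, are constructed in [8].
- For KdV on the line, white noise is invariant [11] and the flow is mixing [20].

To our knowledge, no solution on the line with white noise or Brownian data was known for either (NLS) or (SM).

### Setting

On $\mathbb R^3$ put $v\cdot v'=\sigma(v_1v_1'+v_2v_2')+v_3v_3'$ and
$$e_1\times e_2=\sigma e_3,\qquad e_2\times e_3=e_1,\qquad e_3\times e_1=e_2.$$
The usual vector identities hold for both signs. Let $o=e_3$, and let $M$ be the component of $\{p\cdot p=1\}$ containing $o$, with metric $\sigma\,dp\cdot dp$. Let $G$ be $SO(3)$ or $SO_0(2,1)$. Write $\hat v=v\times(\cdot)$ and $P_pv=v-(p\cdot v)p$. The tangent plane $T_pM$ is a complex line with $i=\hat p$, and we identify $T_oM$ with $\mathbb C$.

The *development* of a path $w:\mathbb R\to\mathbb C$ with $w(0)=0$ is
$$dR=R\circ d\hat w,\quad R(0)=1,\qquad S=Ro,\qquad I(x)=\int_0^xR\circ dw=\int_0^xS\times\circ\, dS. \tag{1}$$
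Let $w$ be a two-sided standard planar Brownian motion. Then $\xi=w'$ is white noise and $S$ is Brownian motion on $M$. Other variances reduce to this one by scaling.

Let $\mu$ be the law of $S$ modulo $G$. It is invariant under translations and reflections of $x$. A random path is *Brownian* if its law modulo $G$ is $\mu$. On the sphere, the *Gibbs measure* is the rotation-invariant Brownian law.

The path $S$ determines $I=I[S]$, for which the Itô and Stratonovich integrals agree. Modulo $G$, it determines the class $[\xi]=\{e^{i\theta}\xi:\theta\in\mathbb R\}$ (Lemma 4). This isomorphism of probability spaces is the Hasimoto transform.

**Definition.** A random continuous map $X:\mathbb R^2\to M$ is an *admissible solution* if:

1. for each $T$ there is $C_T$ such that, for $|t|\le T$, the law of $X(t)$ modulo $G$ is at most $C_T\mu$;
2. for all $s,t$ and $\phi\in C_c^\infty(\mathbb R)$, almost surely
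$$\langle X(t)-X(s),\phi\rangle=\int_s^t\langle I[X(t')],\phi''\rangle\,dt'. \tag{2}$$

Equation (2) is the weak form of (SM), without renormalization.

### Results

**Theorem 1.** For $\sigma=\pm1$ there are $G$-equivariant Borel maps $\Phi_t$, defined $\mu$-almost everywhere, with the following properties.

(a) If $S$ is Brownian, then $X(t)=\Phi_tS$ is an admissible solution with $X(0)=S$, and every $X(t)$ is Brownian.

(b) Every admissible solution satisfies $X(t)=\Phi_tX(0)$ for all $t$, almost surely.

(c) $\Phi_{t+s}=\Phi_t\Phi_s$ almost everywhere, and $\Phi_t$ commutes with translations. On the sphere it preserves the Gibbs measure.

**Theorem 2.** Let $\sigma=1$. Start the chain
$$\dot S_j=\varepsilon^{-2}S_j\times(S_{j+1}+S_{j-1}),\qquad j\in\mathbb Z,$$
from its Gibbs state, the stationary Markov chain with transition density proportional to $e^{p\cdot p'/\varepsilon}$. Interpolate linearly, with $S_j$ placed at $x=\varepsilon j$. As $\varepsilon\to0$, this field converges in law in $C(\mathbb R^2)$ to $\Phi_tS$, where $S$ has the Gibbs law.

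Let $\Psi_t$ be the measure-preserving flow on classes $[\xi]$ that corresponds to $\Phi_t$. Write $\tau_yf=f(\cdot-y)$ and $\Gamma_kf=e^{ikx}f$. Fix a real window $0\ne\chi\in C_c^\infty$, and numbers $1\le q<\infty$ and $\eta>2/q$. Define the weighted modulation space $\mathcal M$ by
$$\mathcal Vf(y,k)=\langle f,e^{-ikx}\chi(x-y)\rangle,\qquad \|f\|_{\mathcal M}=\|(1+|y|+|k|)^{-\eta}\,\mathcal Vf\|_{L^q(\mathbb R^2)}.$$

**Theorem 3.** Let $\sigma=\pm1$.

(a) $\Psi_t\Gamma_k=\tau_{2kt}\Gamma_k\Psi_t$. The flow $\Psi_t$ has absolutely continuous spectrum on mean-zero functions. In particular, it is mixing.

(b) There is a process $u\in C(\mathbb R;\mathcal M)$, measurable with respect to $\xi$, such that $u(0)=\xi$, $[u(t)]=\Psi_t[\xi]$, and every $u(t)$ is white noise.

(c) Let $\varepsilon\to0$ and $L\to\infty$ with $L\le\varepsilon^{-1/2}$. Let $\xi_\varepsilon$ be $(1+\varepsilon\partial_x)^{-1}$ applied to the $L$-periodic extension of $\xi|_{[-L/2,L/2]}$. Let $u_\varepsilon$ solve (NLS) with data $\xi_\varepsilon$. Then for every $t$,
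$$\inf_{\theta\in\mathbb R}\|e^{i\theta}u_\varepsilon(t)-u(t)\|_{\mathcal M}\to0\quad\text{in probability.}$$

Working modulo phase covers at once every renormalization $|u|^2\mapsto|u|^2-c(t)$. We make no claim about the phase itself, and on the line one should not expect a deterministic counterterm. Indeed, for the free evolution of white noise cut off at frequency $N$, the variance of $\iint\psi|u|^2\,dx\,dt$ grows like $\log N$ unless $\int\psi\,dx\equiv0$. This observation is not used below.

### Method

Guo, Ren and Wang [7] approach the scaling threshold for the derivative NLS in two steps. They pass to a gauge-equivalent equation. They then estimate unit frequency boxes uniformly and sum in $\ell^q$ with $q$ large. The Hasimoto gauge resembles their first step, and we use their box summation in Sections 6 and 7 for continuity and convergence in $\mathcal M$.

White noise has size one on every box, so it lies at the endpoint $q=\infty$, where their contraction argument is unavailable. Our proof rests on a Bäcklund transformation which

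- preserves $\mu$,
- maps admissible solutions to admissible solutions, and
- approximates one short time step of (SM).

These three facts give uniqueness by a telescoping sum. This is a discrete version of the commuting flows of Killip and Vişan [12, 11]. Measure preservation also replaces stability estimates in [6]. For smooth curves the transformation is the classical Darboux, or bicycle, transformation [2, 18]. We prove that it preserves $\mu$ by time reversal, as in Brownian versions of Burke's theorem [15]. Lemma 5 is a commutator estimate in the spirit of [5].

## 2. Preliminary estimates

Let $K$ be the convex hull of $M$. On the sphere, let $|v|_p=|v|$ be the Euclidean norm. In the hyperbolic case $K=\{p\cdot p\ge1,\ p_3>0\}$, and we set $|v|_p=|g^{-1}v|$, where $g\in G$ and $go=p/\sqrt{p\cdot p}$. Let $d$ be the associated length distance on $K$, and let $\bar d=\min(d,1)$. Then
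$$|v|_{p'}\le e^{d(p,p')}|v|_p,\qquad 1-e^{-d(p,p')}\le|p-p'|_p\le e^{d(p,p')}-1,\qquad |v|_{p'}\le C(1+|p-p'|_p)|v|_p. \tag{3}$$
These are trivial on the sphere. In the hyperbolic case, the first holds because a boost of length $l$ has norm $e^l$. The second follows by integrating along paths. For the third, take $p=ro$ and distinguish whether $|p-p'|\le r/4$.

We write $F=O(\theta)$ if $\|F\|_{L^r(\mathbb P)}\le C_r\theta$ for every $r<\infty$, locally uniformly in space and time. Vectors attached to a path $S$ are measured in $|\cdot|_{S(0)}$. Such bounds multiply, by Hölder's inequality.

The linear equation (1) gives $\sup_{|x|\le C}|R(x)^{\pm1}|=O(1)$, so the base point may be replaced by any $S(x)$ with $x$ bounded. By $G$-invariance we may also restart (1) at the left end of an interval. We can then use the Itô equations
$$dS=R(dw\times o)-\sigma S\,dx,\qquad dI=S\times dS=R\,dw$$
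and the Burkholder–Davis–Gundy (BDG) inequality.

Put $W[S]=R(0)w$, where $R$ is any parallel frame along $S$ and $w$ is its driving path. This is an equivariant functional with values in $T_{S(0)}M$.

**Lemma 4.** Let $S$ be Brownian, $x_j=jx/m$ and $S_j=S(x_j)$. Then
$$I_m(x):=\sum_{j<m}S_j\times S_{j+1}=I(x)+O(m^{-1/2}),$$
$$W_m(x):=\sum_{j<m}e^{\sigma|x_j|/2}P_{S_0}\cdots P_{S_j}(S_j\times S_{j+1})=W(x)+O(m^{-1/2}).$$
Moreover, $P_{S_i}\cdots P_{S_j}=O(1)$.

*Proof.* By reflection assume $x>0$, and put $\delta=x/m$. The matrices
$$g_j=R(x_j)^{-1}R(x_{j+1})=1+\widehat{\Delta w_j}+O(\delta)$$
are independent. By Itô's formula their mean is $\operatorname{diag}(e^{-\sigma\delta/2},e^{-\sigma\delta/2},e^{-\sigma\delta})$.

Put $\zeta_j=o\times g_jo-\Delta w_j$ and $A_j=e^{\sigma\delta/2}P_og_jP_o$. Both $\zeta_j$ and $A_j-P_o$ are centered and $O(\delta)$. BDG and Gronwall's inequality give $A_i\cdots A_j=P_o+O(\delta^{1/2})$, which proves the last claim. Finally,
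$$I_m=\sum_j R(x_j)(\Delta w_j+\zeta_j),\qquad W_m=\sum_j A_0\cdots A_{j-1}(\Delta w_j+\zeta_j),$$
and BDG gives the first two claims. ∎

Fix a smooth probability density $\rho$ supported in $(0,1)$, and let $f^\delta(x)=\int f(x+\delta y)\rho(y)\,dy$.

**Lemma 5.** Let $S$ be Brownian and $\check S^\delta=\frac12(3-S^\delta\cdot S^\delta)S^\delta$. Then
$$\mathcal R^\delta:=S^\delta\times\partial_xI^\delta+\partial_x\check S^\delta=O(\delta^{1/2}).$$

*Proof.* Fix $x$. Put $s=S(x)$, $D(y)=S(y)-s$ and $\kappa(y)=\delta^{-1}\rho((y-x)/\delta)$. On the support of $\kappa$ we have $D=O(\delta^{1/2})$. By BDG,
$$V:=\partial_xS^\delta=\int\kappa\,dS=O(\delta^{-1/2}),\qquad \partial_xI^\delta=s\times V+A,\qquad A:=\int\kappa\,D\times dS=O(1).$$
We have $s\cdot D=-\frac12D\cdot D$ and $s\cdot dS=-D\cdot dS-\sigma\,dy$. Hence $s\cdot S^\delta$ and $S^\delta\cdot S^\delta$ are $1+O(\delta)$, and $S^\delta\cdot V=O(1)$. Also
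$$s\times A=\int\kappa\,\big(D\,(s\cdot dS)-(s\cdot D)\,dS\big)=O(\delta^{1/2}).$$
Therefore
$$S^\delta\times\partial_xI^\delta=(S^\delta\cdot V)s-V+O(\delta^{1/2}),\qquad \partial_x\check S^\delta=V-(S^\delta\cdot V)s+O(\delta^{1/2}).$$
Adding these proves the lemma. ∎

Consider a pair $(X,H)$ of jointly measurable random fields with values in $K\times\mathbb R^3$. Call it *tame* if (2) holds with $H$ in place of $I[X]$, and
$$|X(t,y)-X(t,x)|_{X(t,x)}=O(|x-y|^{1/2}),\qquad |H(t,x)|_{X(t,0)}=O(1). \tag{4}$$
An admissible solution gives a tame pair, with constants depending only on the $C_T$. For a smooth compactly supported probability density $\phi$, write $X_\phi(t)=\langle X(t),\phi\rangle\in K$.

**Lemma 6.** (a) A tame pair satisfies
$$\bar d(X(s,x),X(t,y))=O(|t-s|^{1/5}+|x-y|^{1/2}).$$
In particular, $X$ has a continuous modification.

(b) Let $X$ be admissible. On the event $d(X(s,0),X(t,0))<1$, both $I[X(t)]-I[X(s)]$ and $W[X(t)]-W[X(s)]$ are $O(|t-s|^{1/25})$.

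*Proof.* (a) Let $\phi$ be a bump of width $\delta$ at $x$. By (3) and (4), $\bar d(X_\phi(t),X(t,x))=O(\delta^{1/2})$. By (2), $X_\phi$ has an absolutely continuous modification, and
$$d(X_\phi(s),X_\phi(t))\le\Big|\int_s^t|\langle H,\phi''\rangle|_{X_\phi}\,dt'\Big|=O(|t-s|\delta^{-2}).$$
Take $\delta=|t-s|^{2/5}$. Kolmogorov's criterion gives the modification.

(b) On this event the norms at the two base points are comparable. Thus (a) and (3) give $X(t,x)-X(s,x)=O(|t-s|^{1/5})$.

Telescope the products in $I_m$ and $W_m$. Each resulting block of consecutive projections belongs to a single path, so it is $O(1)$ by Lemma 4. The two differences are therefore $O(m^{-1/2}+m^2|t-s|^{1/5})$. Take $m\approx|t-s|^{-2/25}$. ∎

## 3. The Bäcklund transformation

Let $\lambda=a+ib$ with $a\ge1$, and put
$$\ell=2\operatorname{Re}\lambda^{-1}=\frac{2a}{|\lambda|^2},\qquad h=\operatorname{Im}\lambda^{-2}=-\frac{\ell b}{|\lambda|^2}.$$
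The map $Q_p=1-\ell\lambda P_p$ fixes $p$ and multiplies $T_pM$ by $-\lambda/\bar\lambda$, so it belongs to $G$. Consider the ODE on $M$
$$n'=\lambda P_nS=a\big(S-(n\cdot S)n\big)+b\,n\times S. \tag{5}$$
Let $N(x,y,p)$, for $x\ge y$, be its solution with value $p$ at $y$. In the hyperbolic case it exists for all $x\geq y$, because $N\cdot S\ge0$ gives $(N\cdot o)'\le C|S|\,N\cdot o$. The same holds for $K$-valued $S$.

**Proposition 7.** For Brownian $S$, equation (5) has a solution $n=n[S]$ on $\mathbb R$ that is a Borel functional of $S$, commutes with $G$ and with translations, and has the following properties.

(a) $n\cdot S-1=O(a^{-1})$ and $n-S=O(a^{-1/2})$.

(b) Let $\mathcal K_y\subset M$ be random sets with $\sup_{p\in\mathcal K_y}e^{d(p,S(y))}=O(1)$ uniformly in $y$. For $1\le r<\infty$,
$$\mathbb E\int_{\mathcal K_y}|N(x,y,p)-n(x)|^r_{n(x)}\,dp\to0\qquad\text{as }x-y\to\infty.$$

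(c) The path $\mathcal B_\lambda S:=S-\ell n'=Q_nS$ is Brownian, and
$$dI[\mathcal B_\lambda S]=dI-\ell\big(\lambda P_n\,dI-i\lambda^2P_nS\,dx\big). \tag{6}$$

(d) On classes $[\xi]$, we have $\mathcal B_{\lambda-ik}\Gamma_k=\Gamma_k\mathcal B_\lambda$.

*Proof.* Let $Y(x)$, $x\in\mathbb R$, be stationary Brownian motion on $M$ with drift $aP_Yo=a\sigma\nabla(o\cdot Y)$. This gradient diffusion is reversible and ergodic. Its invariant density is proportional to $e^{-2a|1-o\cdot Y|}$. Define paths $F_\pm$ in $G$ and $S_\pm$ in $M$ by
$$F_\pm'=F_\pm(\pm a\,o\times Y-bY)^\wedge,\qquad F_\pm(0)=1,\qquad S_\pm=F_\pm Y.$$
Since $(o\times Y)\times Y=-P_Yo$,
$$dS_\pm=F_\pm(dY\mp aP_Yo\,dx). \tag{7}$$

For $S_+$ the drift cancels. Thus $F_+(x_0)^{-1}S_+$ is a Brownian motion on $[x_0,\infty)$ in the filtration of $Y$, for every $x_0$. Hence $S_+$ is Brownian. The path $S_-(-x)$ is obtained from $Y(-x)$ by the $+$ construction with $-b$ in place of $b$. By reversibility, $S_-$ is Brownian too.

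Take $S=S_+$ and $n=F_+o$. Differentiating gives (5). Also $n\cdot S=o\cdot Y$, and the area element of $M$ is $d(o\cdot p)\,d\varphi$ in polar coordinates. The invariant density therefore gives (a).

For (b), differentiating $1-N\cdot n$ gives
$$|1-N(x,y,p)\cdot n(x)|=|1-p\cdot n(y)|\exp\Big(-a\int_y^x(N+n)\cdot S\Big).$$
In the hyperbolic case $(N+n)\cdot S\ge2$, and (b) follows. On the sphere, the Jacobian of $p\mapsto N$ is $\exp(-2a\int_y^xN\cdot S)$, and its average over $p$ is one. By Cauchy–Schwarz, the average of $|1-N\cdot n|$ is at most $2\exp(-a\int_y^xo\cdot Y)$. Since $\mathbb E\,o\cdot Y>0$, the ergodic theorem and bounded convergence give (b).

In particular,
$$n(x)=\lim_{y\to-\infty}\ \operatorname*{average}_{d(p,S(y))\le1}N(x,y,p)\quad\text{in }L^1(\mathbb P). \tag{8}$$
So $n$ is a functional of $S$ with the stated symmetries, and the conclusions transfer to every Brownian path.

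For (c), note that the $T_oM$ components of $\pm a\,o\times Y-bY$ are $i\lambda P_oY$ and $-i\bar\lambda P_oY$. Hence $Q_o$ maps the second vector to the first, and $F_+Q_o=Q_oF_-$. It follows that $Q_nS=F_+Q_oY=Q_oS_-$, which is Brownian.

By (7), $d(Q_nS)=Q_n(dS+2aP_Sn\,dx)$. Thus
$$dI[Q_nS]=Q_n(dI+2a\,S\times n\,dx).$$
Since $S\times n=-iP_nS$ and $2a\lambda/\bar\lambda=\ell\lambda^2$, this is (6).

For (d), replace $b$ by $b-k$ and keep $Y$ fixed. For either sign, $S_\pm$ becomes $gS_\pm$, where $g'=kg\hat S_\pm$. If $R$ is a parallel frame of $S_\pm$ driven by $dw$, then $gRe^{-kx\hat o}$ is a parallel frame of $gS_\pm$ driven by $e^{ikx}dw$. So both Hasimoto transforms are multiplied by $e^{ikx}$. ∎

Define $\mathcal C_\lambda S=(\mathcal B_\lambda S)(\cdot+\ell)$. This map preserves $\mu$. From now on, $\lambda\to\infty$ means that $a\to\infty$ with $|b|-a$ bounded. Then $\ell\approx a^{-1}$ and $|h|\approx a^{-2}$.

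**Lemma 8.** As $\lambda\to\infty$, we have $\mathcal C_\lambda S=S+h\,\partial_x^2H_\lambda[S]$, where $H_\lambda=I+O(a^{-1/2})$.

*Proof.* Put $z=n\cdot S$. From (5),
$$an'-b\,S\times n'=|\lambda|^2(S-n)+(1-z)\big(a^2n-b^2S+ab\,n\times S\big).$$
The last term is $O(a^{1/2})$, by Proposition 7(a) and $|a^2-b^2|\le Ca$.

We have $S\times n'\,dx=d(S\times n)+n\times dS$, and $n$ is adapted. So BDG gives $\int_0^xS\times n'=I(x)+O(a^{-1/2})$. Therefore
$$\int_0^x(S-n)=\frac\ell2\big(S(x)-S(0)\big)-\frac b{|\lambda|^2}I(x)+O(a^{-3/2}). \tag{9}$$

Now $\mathcal C_\lambda S-S=\partial_x(f_1+f_2)$, where
$$f_1(x)=\int_0^\ell\big(S(x+s)-S(x+\ell)\big)ds,\qquad f_2(x)=\ell\,(S-n)(x+\ell).$$
Increments of $S$ and $I$ over length $\ell$ are $O(a^{-1/2})$. By Fubini and (9),
$$\int_0^xf_1=-\frac{\ell^2}2\big(S(x)-S(0)\big)+O(a^{-5/2}),$$
$$\int_0^xf_2=\frac{\ell^2}2\big(S(x)-S(0)\big)+hI(x)+O(a^{-5/2}).$$
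Take $H_\lambda=h^{-1}\int_0^x(f_1+f_2)$. ∎

## 4. The transformation maps solutions to solutions

**Proposition 9.** If $X$ is admissible, then $\mathcal C_\lambda X(t)$ has a modification that is admissible with the same constants $C_T$.

*Proof.* Fix $\lambda$, and write $I=I[X(t)]$ and $n=n[X(t)]$. Let $Z_v$ be the vector field $p\mapsto P_pv$ on $M$. The fields $-iZ_v=v\times p$ are Killing, hence holomorphic. With the convention $[A,B]=DB\,A-DA\,B$, it follows that
$$[\alpha Z_v,\beta Z_{v'}]=-i\alpha\beta\,Z_{v\times v'}\qquad(\alpha,\beta\in\mathbb C). \tag{10}$$
Set
$$A=\lambda Z_X,\qquad B=\lambda Z_{\partial_xI}-i\lambda^2Z_X.$$
Subscripts on $A$ and $B$ will indicate the spatial point.

If $N$ solves (5) with $S=X(t)$, we define the distribution $B(N)$ by integrating by parts. Using (5) for $N'$, we get
$$\langle B(N),\phi\rangle=\int\mathcal P(N,X,I,\phi,\phi')\,dx \tag{11}$$
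for a fixed polynomial $\mathcal P$. We will prove that $\partial_tn=B(n)$.

*Step 1: finite intervals.* Put $A^\delta=\lambda Z_{X^\delta}$ and $B^\delta=\lambda Z_{\partial_xI^\delta}-i\lambda^2Z_{\check X^\delta}$. We have $\partial_tX^\delta=\partial_x^2I^\delta$ and $X^\delta\times\check X^\delta=0$. So (10) gives
$$\partial_tA^\delta-\partial_xB^\delta-[A^\delta,B^\delta]=i\lambda^2Z_{\mathcal R^\delta}.$$
Let $N^\delta(t,x,y,p)$ be the flow of $A^\delta$. It is absolutely continuous in $t$. The vector $e=\partial_tN^\delta-B^\delta_x(N^\delta)$ solves
$$\partial_xe=DA^\delta(N^\delta)\,e+i\lambda^2Z_{\mathcal R^\delta}(N^\delta),\qquad e|_{x=y}=-B_y^\delta(p).$$
Its homogeneous part is $-D_pN^\delta\,B^\delta_y(p)$.

By Lemma 5 and Fubini, $\mathcal R^\delta\to0$ in $L^1_{\rm loc}(dt\,dx)$ almost surely along a subsequence. Also $I^\delta\to I$ in $L^1_{\rm loc}$. Since $X$ is continuous, $N^\delta$ and its $p$-derivatives converge locally uniformly, together with their first derivatives in $x$ and $y$. After integrating by parts the terms containing a derivative of $I^\delta$, we can therefore pass to the limit. This gives
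$$\partial_tN=B_x(N)-B_yN,\qquad \partial_yN=-A_yN \tag{12}$$
as distributions on $\{x>y\}$. Here $A_y$ and $B_y$ act as derivations in $p$. The second identity is the backward equation for the flow of (5).

*Step 2: sending the left endpoint to $-\infty$.* Let $\psi=\rho(\cdot-y_0)$, with $y_0$ far to the left of the support of $\phi$.

On the sphere, let $\varpi(t,p)$ be the uniform probability density. In the hyperbolic case, let $\varpi=f(p\cdot c(t))$, where $c=X_\psi/\sqrt{X_\psi\cdot X_\psi}$ and $0\le f\in C_c^\infty$ is normalized so that $\int\varpi\,dp=1$. By (2), $\partial_t\varpi$ is a functional of $X(t)$.

Put $E_y=\lambda Z_{I(y)-I(y_0)}$ and $J_y=-i\lambda^2Z_{X(y)}$, so that $B_y=\partial_yE_y+J_y$. Integrating (12) by parts in $y$ and $p$ gives
$$\frac d{dt}\iint\langle N,\phi\rangle\,\psi\varpi\,dp\,dy=\iint\langle B(N),\phi\rangle\,\psi\varpi\,dp\,dy+\iint\langle N,\phi\rangle\,\kappa\,dp\,dy, \tag{13}$$
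where
$$\kappa=\psi\,\partial_t\varpi+(\psi'E_y-\psi E_yA_y-\psi J_y)^*\varpi$$
and $*$ denotes the formal adjoint on $M$.

The operator in parentheses kills constants, so $\int\kappa\,dp=0$. We may therefore replace $N$ by $N-n$ in the last term of (13).

The kernels $\varpi$ and $\kappa$ are equivariant functionals of $X(t)|_{[y_0,y_0+1]}$. Their suprema are $O(1)$, and their supports in $p$ satisfy the hypothesis of Proposition 7(b). These bounds are uniform in $y_0$, by translation invariance of $\mu$.

Let $y_0\to-\infty$. By Proposition 7(b), (11) and Hölder's inequality, the three double integrals in (13) converge to $\langle n,\phi\rangle$, $\langle B(n),\phi\rangle$ and $0$. The convergence holds in $L^1(\mathbb P\otimes dt)$ on bounded time intervals, in the norm $|\cdot|_{X(t,0)}$. Since $X(t,0)$ is almost surely locally bounded, $\partial_tn=B(n)$ almost surely.

*Step 3: conclusion.* Let $\tilde X=\mathcal B_\lambda X=X-\ell\,\partial_xn$. By (6),
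$$\partial_t\tilde X=\partial_x\big(\partial_xI-\ell B(n)\big)=\partial_x^2I[\tilde X].$$
The averages in (8) are continuous functionals of the path, and they converge locally uniformly in $t$. Hence $\langle\tilde X(t),\phi\rangle$ is continuous in probability. So (2) holds for $\tilde X$ for every pair $s,t$.

Since $\mathcal B_\lambda$ preserves $\mu$, the law of $\tilde X(t)$ modulo $G$ is at most $C_T\mu$. Lemma 6(a) gives a continuous modification. Translation by $\ell$ preserves admissibility. ∎

## 5. Proofs of Theorems 1 and 2

**Proposition 10 (uniqueness).** Let $X$ be admissible. If $\lambda\to\infty$, $m\in\mathbb N$ and $mh\to t$, then $\mathcal C_\lambda^mX(0)\to X(t)$ locally uniformly in $x$, in probability.

*Proof.* Fix a smooth compactly supported probability density $\phi$. Let $X'$ be any admissible solution with the same constants as $X$. By (2) and Lemma 8,
$$X'_\phi(s+h)-(\mathcal C_\lambda X')_\phi(s)=\int_s^{s+h}\big\langle I[X'(t')]-H_\lambda[X'(s)],\phi''\big\rangle\,dt'.$$
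By Lemma 6(a) and Kolmogorov's estimate, $d(X'(s,0),X'(t',0))<1$ throughout this interval, except on an event of probability at most $C|h|^2$. Outside that event, Lemmas 6(b) and 8 show that the integral is $O(|h|^{26/25})$. Since $\bar d\le1$, (3) gives
$$\mathbb E\,\bar d\big(X'_\phi(s+h),(\mathcal C_\lambda X')_\phi(s)\big)\le C|h|^{26/25}.$$

By Proposition 9, we may take $X'=\mathcal C_\lambda^{m-1-j}X$ and $s=jh$, for $0\le j<m$. The constant is the same for all $j$. Summing and using the triangle inequality,
$$\mathbb E\,\bar d\big(X_\phi(mh),(\mathcal C_\lambda^mX)_\phi(0)\big)\le C|h|^{1/25}.$$
The laws of both paths modulo $G$ are bounded by a fixed multiple of $\mu$, so the paths are equicontinuous in probability. Letting $\phi$ concentrate at a point finishes the proof. ∎

**Proposition 11 (convergence of approximations).** Let $(X^k,H^k)$ satisfy (2) with $H^k$ in place of $I[X^k]$, where $X^k$ is continuous and $K$-valued. Assume:

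1. $X^k(0,0)$ is tight;
2. (4) holds uniformly in $k$, on events $\mathcal E_k$ with $\mathbb P(\mathcal E_k)\to1$;
3. for each $t$ there are random $g_k\in G$ such that the finite-dimensional laws of $(g_kX^k(t),g_kH^k(t))$ converge to those of $(S,I)$ in (1).

Then $X^k$ is tight in $C(\mathbb R^2;K)$, and every limit point is an admissible solution with Brownian marginals. If $X^k(0)$ converges in probability, then so does $X^k$.

*Proof.* Conditioning on $\mathcal E_k$ does not affect limits in law. Tightness follows from Lemma 6(a) and Kolmogorov's criterion. By assumption 3, any limit point $X$ has Brownian marginals.

Consider the continuous functional
$$\Lambda_m(X)=\langle X(t)-X(s),\phi\rangle-\int_s^t\langle I_m[X(t')],\phi''\rangle\,dt'.$$
Assumptions 2 and 3 and Lemma 4 give
$$\limsup_k\ \mathbb E\,1_{\mathcal E_k}\int_s^t\!\!\int|H^k-I_m[X^k]|_{X^k(t',0)}\,|\phi''|\,dx\,dt'\le Cm^{-1/2}.$$
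The variables $\sup_{t'\in[s,t]}|X^k(t',0)|$ are tight. Hence $\Lambda_m(X)\to0$ in probability as $m\to\infty$. By Lemma 4, $X$ satisfies (2).

For the last claim we argue as in Gyöngy–Krylov [9]. Any joint limit in law of two subsequences is a pair of admissible solutions with the same initial data. The two are equal by Proposition 10. So $X^k$ is Cauchy in probability. ∎

**Proof of Theorem 1.** Let $\lambda=k(1-i)$, so that $h=1/(2k^2)$. For $j\ge0$ set $X^k(jh)=\mathcal C_\lambda^jS$. Interpolate linearly in time, and put $H^k(t)=H_\lambda[X^k(jh)]$ for $jh\le t<(j+1)h$. For negative times use $\bar\lambda$ in the same way.

Each $X^k(jh)$ is Brownian. Consecutive paths differ by $O(k^{-1/2})$, by Proposition 7(a). Together with Lemma 8, this verifies the hypotheses of Proposition 11. So $X^k$ converges in probability to an admissible solution with Brownian marginals.

Define $\Phi_tS$ as the limit along an almost surely convergent subsequence. It is equivariant, and (a) holds. Proposition 10 gives (b). Applying (b) to time and space translates of a solution gives the first two claims of (c). The last claim follows from (a) and equivariance. ∎

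**Proof of Theorem 2.** For fixed $\varepsilon$, the vector field is Lipschitz in $\ell^\infty$ and has finite range. By Picard iteration, the flow is the pointwise limit of the flows of finite chains with free ends. These preserve phase volume and energy, hence the finite marginals of the Gibbs state. So the Gibbs state is invariant.

Define $H_0=0$ and $H_{j+1}-H_j=S_j\times S_{j+1}$. Then
$$\dot S_j=\varepsilon^{-2}(H_{j+1}-2H_j+H_{j-1}).$$
Let $X^\varepsilon$ be the interpolated spin field. Let $H^\varepsilon$ be the linear interpolation of $H_j$, convolved with $\varepsilon^{-1}(1-|x|/\varepsilon)_+$. Then $\partial_tX^\varepsilon=\partial_x^2H^\varepsilon$ exactly.

At a fixed time, given $S_j$, the increment $S_{j+1}-S_j$ has mean $-\varepsilon S_j+O(\varepsilon^2)$ and covariance $\varepsilon P_{S_j}+O(\varepsilon^2)$. Its $r$-th moment is at most $C_r\varepsilon^{r/2}$. BDG gives (4). The diffusion approximation theorem [19, §11.2], applied to the Markov chain $(S_j,H_j)$, gives assumption 3 of Proposition 11.

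Every limit point is thus an admissible solution with Gibbs initial law. Theorem 1(b) identifies it. ∎

## 6. Proof of Theorem 3(a) and (b)

**Galilean covariance.** On classes $[\xi]$, the maps $\Gamma_k$ and $\tau_y$ commute. Let $\lambda'=\lambda-ik$, with associated numbers $\ell'$ and $h'$. Proposition 7(d) gives
$$\mathcal C_{\lambda'}^m\Gamma_k=\tau_{m(\ell-\ell')}\Gamma_k\mathcal C_\lambda^m.$$
We have $\ell-\ell'=2kh+O(a^{-3})$ and $h'/h\to1$. Let $\lambda\to\infty$ and $mh\to t$. All the maps preserve measure, so Proposition 10 gives strong convergence of their composition operators on $L^2(\mu)$. Hence $\Psi_t\Gamma_k=\tau_{2kt}\Gamma_k\Psi_t$.

**Mixing.** Composition with $\Psi_t$, $\tau_y$ and $\Gamma_k$ defines strongly continuous unitary groups on $L^2(\mu)$. Let $f$ have mean zero, and let $m_f(d\alpha,d\beta)$ be its joint spectral measure for the commuting groups $(\Psi_t,\tau_y)$. White noise is ergodic under translations, so $m_f\{\beta=0\}=0$.

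By Galilean covariance, the $\Psi$-spectral measure of $f\circ\Gamma_k$ is the image of $m_f$ under $(\alpha,\beta)\mapsto\alpha-2k\beta$. Let $\mathcal N\subset\mathbb R$ be a Lebesgue-null Borel set. By Fubini, this image measure gives $\mathcal N$ mass zero for almost every $k$. So the spectral projection onto $\mathcal N$ kills $f\circ\Gamma_k$ for almost every $k$. Letting $k\to0$ shows that it kills $f$.

The spectrum is therefore absolutely continuous, and the Riemann–Lebesgue lemma gives mixing.

**Construction of $u$.** Let $S$ be the development of $w$, and let $X(t)=\Phi_tS$. By Lemma 6 and Kolmogorov's criterion, $W[X(t)](x)$ has a jointly continuous modification. In the hyperbolic case, apply the criterion on the events $\sup_{|t|\le T}|X(t,0)|\le C$.

Choose measurably a continuous path $g(t)\in G$ with $g(t)o=X(t,0)$ and $g(0)=1$. Put
$$u(t)=\partial_x\,g(t)^{-1}W[X(t)].$$
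We make this choice first when $\langle\xi,\chi\rangle>0$, and extend it so that $e^{i\theta}\xi$ produces $e^{i\theta}u$. Then $[u(t)]=\Psi_t[\xi]$, and the law of $u(t)$ is phase invariant. So $u(t)$ is white noise.

**One box.** Let $v(t)=\langle W[X(t)],\chi'\rangle$. Then $|\mathcal Vu(t)(0,0)|^2=\sigma\,v(t)\cdot v(t)$. The increments of this quantity are $O(|t-s|^{1/25})$. On the event of Lemma 6(b), this follows from that lemma. On its complement, it follows from Lemma 6(a) and Gaussian moments. Kolmogorov's estimate gives
$$\mathbb E\sup_{|t|\le T}|\mathcal Vu(t)(0,0)|^q<\infty.$$

**All boxes.** Apply this bound to the white noise $\tau_{-y}\Gamma_{-k}\xi$. By Galilean covariance,
$$\mathbb E\sup_{|t|\le T}|\mathcal Vu(t)(y+2kt,k)|^q\le C_{T,q}\qquad\text{uniformly in }(y,k)\in\mathbb R^2.$$
Since $\eta q>2$, we can integrate this against $(1+|y|+|k|)^{-\eta q}$. By dominated convergence, $t\mapsto\mathcal Vu(t)(y+2kt,k)$ is almost surely continuous in the weighted $L^q$ space. The shears $(y,k)\mapsto(y+2kt,k)$ act strongly continuously on that space. Hence $u\in C(\mathbb R;\mathcal M)$. ∎

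## 7. Proof of Theorem 3(c)

**Lemma 12.** Let $(S_\varepsilon,I_\varepsilon)$ be the development of $w_\varepsilon(x)=\int_0^x\xi_\varepsilon$. Then $w_\varepsilon-w$, $S_\varepsilon-S$ and $I_\varepsilon-I$ are $O(\varepsilon^{1/2})$. Also $S_\varepsilon(x)-S_\varepsilon(y)=O(|x-y|^{1/2})$, uniformly in $\varepsilon$.

*Proof.* Work on a fixed interval, and restart the developments at its left end. The function $v=\varepsilon\xi_\varepsilon$ is $O(\varepsilon^{1/2})$ and satisfies $dv=-\xi_\varepsilon\,dx+dw$. This proves the claim for $w_\varepsilon$.

Put
$$\mathsf L(v)=\begin{pmatrix}\hat v&v\\0&0\end{pmatrix},\qquad \mathsf R_\varepsilon=\begin{pmatrix}R_\varepsilon&I_\varepsilon\\0&1\end{pmatrix},\qquad\text{so that}\qquad \mathsf R_\varepsilon'=\mathsf R_\varepsilon\mathsf L(\xi_\varepsilon).$$
Gaussian concentration gives $\exp(C\int|\xi_\varepsilon|)=O(e^{C'\varepsilon^{-1/2}})$. By Gronwall's inequality, we may therefore ignore perturbations of $\xi_\varepsilon$ of size $O(e^{-c/\varepsilon})$, and events of probability at most $Ce^{-c/\varepsilon}$. This lets us replace $\xi_\varepsilon$ by the adapted Ornstein–Uhlenbeck process $(1+\varepsilon\partial_x)^{-1}\xi$, and stop when $|v|\ge1$.

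Let $f(v)=e^{\mathsf L(v)}$. Since $Df(v)\xi_\varepsilon=\mathsf L(\xi_\varepsilon)f(v)$, Itô's formula gives
$$d(\mathsf R_\varepsilon f)=(\mathsf R_\varepsilon f)\,f^{-1}\big(Df(v)\,dw+\tfrac12\Delta f(v)\,dx\big).$$
The coefficients are Lipschitz on $|v|\le1$. At $v=0$ this is the Itô form of (1). BDG and Gronwall give $\mathsf R_\varepsilon-\mathsf R=O(\varepsilon^{1/2})$.

This proves the increment bound for $|x-y|\ge\varepsilon$. For $|x-y|\le\varepsilon$, it follows directly from the ODE and $\xi_\varepsilon=O(\varepsilon^{-1/2})$. ∎

Let $\gamma$ be the law of $\xi_\varepsilon$. It is the Gaussian measure on $\mathbb T_L=\mathbb R/L\mathbb Z$ with formal density $\exp(-\frac12\int(|u|^2+\varepsilon^2|u_x|^2))$. Put $V(u)=\frac{\sigma\varepsilon^2}8\int_{\mathbb T_L}|u|^4$.

We use two results of Bourgain.

- Periodic (NLS) is globally well-posed in $L^2$, and higher regularity persists. On the unit circle, $H^s$ norms grow by at most a constant factor over a time that is a negative power of $2+\|u(0)\|_{L^2}$ [3].
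- For every $B$, the measure $1_{\{\|u\|_{L^2}\le B\}}e^V\gamma$ is invariant [4].

Letting $B\to\infty$, the σ-finite measure $\nu=e^{V-\mathbb EV}\gamma$ is invariant. Measures of this kind are the approximations to white noise used in [16].

**Lemma 13.** There are events $\mathcal E_\varepsilon$, with probability tending to one, such that for all $|t|\le1/\varepsilon$ and all Borel sets $\mathcal A$,
$$\mathbb P\big(\mathcal E_\varepsilon\cap\{u_\varepsilon(t)\in\mathcal A\}\big)\le e^{4\varepsilon^{1/8}}\gamma(\mathcal A).$$

*Proof.* The covariance kernel of $\gamma$ is bounded by $C\varepsilon^{-1}e^{-\operatorname{dist}(x,y)/\varepsilon}$. Hence $\operatorname{Var}V\le CL\varepsilon\le C\varepsilon^{1/2}$. Also $\mathbb E\|\xi_\varepsilon\|_{H^{1/3}}^2\le CL\varepsilon^{-5/3}$. Put $\theta=\varepsilon^{1/8}$ and
$$\mathcal D=\{|V-\mathbb EV|\le\theta,\ \|u\|_{H^{1/3}}\le\varepsilon^{-2}\},\qquad \mathcal D'=\{|V-\mathbb EV|\le2\theta\}.$$
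By hypercontractivity, $\gamma(\mathcal D^c)\le C_r\varepsilon^r$ for every $r$. On $\mathcal D'$, the density $d\nu/d\gamma$ lies between $e^{-2\theta}$ and $e^{2\theta}$.

Take data in $\mathcal D$ and rescale to the unit circle. The local theory bounds $\|u\|_{H^{1/3}}$, and hence $\|u_t\|_{H^{-2}}$, by $\varepsilon^{-C}$ for a time $\varepsilon^C$. By interpolation and $H^{1/4}\subset L^4$, the solution stays in $\mathcal D'$ for $|t|\le\delta:=\varepsilon^{C'}$.

Let $\mathcal E_\varepsilon$ be the event that $u_\varepsilon(j\delta)\in\mathcal D$ whenever $|j\delta|\le1/\varepsilon$. If a solution starts in $\mathcal D$, then at its first grid time outside $\mathcal D$, in either time direction, it lies in $\mathcal D'\setminus\mathcal D$. Invariance of $\nu$ gives
$$\mathbb P(\mathcal E_\varepsilon^c)\le C(\varepsilon\delta)^{-1}\gamma(\mathcal D^c)\to0.$$
On $\mathcal E_\varepsilon$, both $u_\varepsilon(0)$ and $u_\varepsilon(t)$ lie in $\mathcal D'$. Invariance of $\nu$ then gives the stated bound. ∎

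**Passing to spin fields.** Let $\tilde u_\varepsilon$ be the smooth solution whose data is a Fourier truncation of $\xi_\varepsilon$. By continuous dependence in $L^2$, we can truncate so high that the following holds with probability tending to one. For all $|t|\le1/\varepsilon$, the two solutions are within $\varepsilon$ in $L^2(\mathbb T_L)$, and their developments are within $\varepsilon$ in $H^1(-L,L)$. We include this event in $\mathcal E_\varepsilon$.

For a smooth solution $\tilde u$, (NLS) is the compatibility condition of
$$R_x=R\,\hat{\tilde u},\qquad R_t=R\,\big(i\tilde u_x-\tfrac\sigma2|\tilde u|^2o\big)^\wedge,\qquad R(0,0)=1.$$
Let $R^\varepsilon$ be this frame for $\tilde u_\varepsilon$, and put
$$X^\varepsilon=R^\varepsilon o,\qquad H^\varepsilon=\int_0^xR^\varepsilon\tilde u_\varepsilon,\qquad W^\varepsilon=R^\varepsilon(t,0)\int_0^x\tilde u_\varepsilon.$$
Then $\partial_tX^\varepsilon=R^\varepsilon\partial_x\tilde u_\varepsilon=\partial_x^2H^\varepsilon$.

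Lemmas 12 and 13 verify the hypotheses of Proposition 11, with $g_k=R^\varepsilon(t,0)^{-1}$. They also give $X^\varepsilon(0)\to S$ in probability. Therefore $X^\varepsilon\to X$ in probability, where $X(t)=\Phi_tS$.

**Returning to NLS.** By Lemmas 4, 12 and 13,
$$\limsup_{\varepsilon\to0}\ \mathbb E\,1_{\mathcal E_\varepsilon}\big|W^\varepsilon(t,x)-W_m[X^\varepsilon(t)](x)\big|_{X^\varepsilon(t,0)}\le Cm^{-1/2},$$
locally uniformly in $x$. Since $W_m$ is a continuous functional, $\langle W^\varepsilon(t),\phi\rangle\to\langle W[X(t)],\phi\rangle$ in probability for every test function $\phi$.

We have $g(t)^{-1}R^\varepsilon(t,0)o\to o$. So there are random angles $\theta_\varepsilon$ with $g(t)^{-1}R^\varepsilon(t,0)-e^{\theta_\varepsilon\hat o}\to0$ in probability. It follows that, for each $(y,k)$,
$$\mathcal V\big(e^{i\theta_\varepsilon}u_\varepsilon(t)-u(t)\big)(y,k)\to0\quad\text{in probability.}$$

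The covariance of $\gamma$ is bounded by that of periodic white noise. By Lemma 13, all moments of $1_{\mathcal E_\varepsilon}\mathcal Vu_\varepsilon(t)(y,k)$ are therefore bounded uniformly in $\varepsilon$, $y$ and $k$. Summing over boxes by dominated convergence gives
$$\mathbb E\,1_{\mathcal E_\varepsilon}\|e^{i\theta_\varepsilon}u_\varepsilon(t)-u(t)\|_{\mathcal M}^q\to0.\qquad∎$$
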